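\documentclass[12pt]{amsart}

\usepackage{fullpage}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exam}[thm]{Example}

\newcommand{\Ql}{\overline{\mathbb{Q}}_{\ell}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{On the completeness of some Deligne--Lusztig type representations}
\author{Claude}
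\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we construct, for a connected reductive group over a finite quotient of a discrete valuation ring, a family of Deligne--Lusztig type representations which satisfies the inner product formula and in which every irreducible representation occurs. There is no condition on the level or on the residue field, and the construction works for every connected linear algebraic group over a finite field. We also define character sheaves on all these groups, and prove that their characteristic functions form a basis of the class functions. For $\mathrm{GL}_n$ over a finite quotient of a discrete valuation ring, these functions are the irreducible characters.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

Let $\mathbb{G}$ be a connected reductive group scheme over $\mathcal{O}_r=\mathcal{O}/\pi^r$, where $\mathcal{O}$ is a complete discrete valuation ring whose residue field $\mathcal{O}/\pi=\mathbb{F}_q$ has characteristic $p$. For $r=1$, the representation theory of $\mathbb{G}(\mathcal{O}_r)$ rests on two theorems of Deligne and Lusztig \cite{DL}: Their virtual representations $R_{T,U}^{\theta}$ satisfy an inner product formula, and every irreducible representation occurs in one of them.

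\vspace{2mm} Lusztig \cite{Lu79} defined $R_{T,U}^{\theta}$ for all $r$, and the first theorem has since been extended in several directions. It holds for regular $\theta$ by \cite{Lu04} and \cite{St09}. Chen \cite{Ch17} computed the inner products with the representations attached to certain other unipotent groups $U^{r-b,b}$, which link the geometric construction to the algebraic one (see \cite{CS17} and \cite{CS23}). More general characters of elliptic tori are treated in \cite{Chan}, \cite{Nie}, and \cite{LNY}.

\vspace{2mm} The second theorem, however, fails for the $R_{T,U}^{\theta}$, already for $\mathrm{SL}_2(\mathcal{O}_2)$ (see \cite{Lu04}), and it has been a basic problem to find varieties which account for the missing representations. Stasinski \cite{St11} showed that a natural enlargement of the family is still insufficient, and introduced varieties attached to ramified tori. Chen \cite{Ch20} used flags to reach the nilpotent representations of $\mathrm{GL}_n$ and $\mathrm{SL}_n$. To our knowledge, no family satisfying both theorems was known for a general $\mathbb{G}$ and $r\geq2$.

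\vspace{2mm} In this paper we construct such a family. Write $\mathbb{G}(\mathcal{O}_r)=G^F$, where $G$ is the algebraic group given by the Greenberg functor, and let $L$ be the Lang map. Our representations are
\begin{equation}\label{key object}
R(\dd):=\sum_{i}(-1)^iH^i_c(L^{-1}(U),L^*\cL_U)_{\theta}.
\end{equation}
Here $U\subseteq G$ is a connected unipotent subgroup, $\cL_U$ is a multiplicative local system on it, and $\theta$ is an irreducible representation of $T^F$, for a connected nilpotent group $T$ normalising $U$. They come from a datum $\dd$ described in Definition~\ref{defi: datum}. We will show that
\begin{equation}\label{main result}
\langle R(\dd),R(\dd')\rangle_{G^F}=\frac{\#\{g\in G^F\mid {^g\dd'}=\dd\}}{|T^F|},
\end{equation}
and that \emph{every irreducible representation of $G^F$ occurs in some $R(\dd)$}. We also determine the dimension and the sign of $R(\dd)$ (see Theorem~\ref{main theorem}). The family contains the $R_{T,U}^{\theta}$ with $\theta$ regular (see Example~\ref{exam: regular}). The proof uses no special property of $G$, so the theorem holds for every connected linear algebraic group over $\mathbb{F}_q$, for instance for the quotients of parahoric group schemes.

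\vspace{2mm} Lusztig \cite{Lu06} also raised the problem of extending character sheaves beyond reductive groups. This was done by Boyarchenko and Drinfeld \cite{BD} for unipotent groups, and by Deshpande \cite{De17} for solvable groups. For the groups $G$ above, sheaves attached to certain classes of characters are studied in \cite{BC} and \cite{Yu}. We define character sheaves on every connected linear algebraic group, and show that their characteristic functions form a basis of the class functions (see Theorem~\ref{thm: character sheaves}). For $\mathrm{GL}_n(\mathcal{O}_r)$ this basis consists of the irreducible characters, each of which is a rational combination of the $R(\dd)$ (see Theorem~\ref{thm: GL}).

\vspace{2mm} The first step is the geometric Clifford theory of Boyarchenko \cite{Bo}, which Deshpande \cite{De16} used to reduce the problem of character sheaves on a general group to a ``Heisenberg case''. Our main work is to solve that case. In it a reductive group acts on a commutative unipotent group with a pairing, but the latter need not be a vector space, the pairing may have a finite kernel, there may be no Levi decomposition, and $p$ may be $2$. We construct a Weil sheaf in this generality, and use it to compute \eqref{key object}. For symplectic groups such a sheaf goes back to Deligne (see \cite{GH}, and \cite{GL} for $p=2$), and the way we use it is related to the base change theorem of \cite{HW}. The resulting formula \eqref{algebraisation} has the same shape as the decomposition in \cite{Nie}; see also \cite{Ta}.

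\vspace{2mm} Two things are not done here. The data $\dd$ are defined by a finite recursion, and we do not list them; for $\mathrm{GL}_n$ this would include classifying matrices over $\mathcal{O}_{\lfloor r/2\rfloor}$ up to conjugation. Also, for a general $G$ we do not compute the transition matrix between characteristic functions and irreducible characters.

\vspace{2mm} We write ${^yx}=yxy^{-1}$, and $H^*_c$ for the alternating sum of cohomology groups. All coefficients are in $\Ql$, with $\ell\neq p$. Subgroups are closed and reduced, and $t$-exactness refers to the perverse $t$-structure.

\section{Deligne--Lusztig varieties attached to Heisenberg triples}\label{section: data}

From now on $G$ is any connected linear algebraic group over $k:=\overline{\mathbb{F}}_q$, $F$ is the Frobenius endomorphism of an $\mathbb{F}_q$-structure, and $L(g):=g^{-1}F(g)$.

\vspace{2mm} A rank one local system $\cL$ on a connected unipotent group $N$ is called multiplicative if its pull-back along the multiplication is $\cL\boxtimes\cL$. If $N$ and $\cL$ are $F$-stable, then the trace function of $\cL$, normalised at $1$, is a character of $N^F$; we denote it by $\chi$. A \emph{triple} $(H,N,\cL)$ consists of a subgroup $H\subseteq G$, possibly disconnected, a connected unipotent normal subgroup $N$ of $H$, and a multiplicative $\cL$ on $N$ whose isomorphism class is fixed by $H$. We always write $Q$ for the unipotent radical of $H^{\circ}$, and put
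\begin{equation*}
V:=Q/N,\qquad \pr\colon H\longrightarrow\Gamma:=H/Q.
\end{equation*}
We need the following facts, for which we refer to \cite[\S7 and Appendix A]{Bo}.
\begin{itemize}
\item[(M1)] $\cL$ comes from a connected central \'etale covering $\widetilde{N}\rightarrow N$ and a faithful character of its kernel, and it is canonically $H$-equivariant. If it is trivial on a connected normal subgroup, then it descends to the quotient. If it is non-trivial, then its cohomology with compact supports vanishes.

\item[(M2)] The multiplicative local systems on a connected commutative unipotent group $C$ form a (perfect) connected unipotent group $C^*$ of the same dimension. The functor $C\mapsto C^*$ is exact, and trace functions identify $(C^*)^F$ with the character group of $C^F$.

\item[(M3)] Let $N\subseteq Z\subseteq Q$, with $Z/N$ connected and commutative. If $h\in H$ centralises $Z/N$, then the pull-back of $\cL$ along $z\mapsto[h,z]$ defines $\varphi_Z(h)\in(Z/N)^*$, and $\varphi_Z$ is a homomorphism of perfect groups. Moreover, $\cL$ extends to a multiplicative local system on $Z$ if and only if $\varphi_Z(Z)$ is trivial.
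\end{itemize}

\begin{defi}
A triple is \emph{Heisenberg} if $V$ is commutative and $\varphi:=\varphi_Q\colon V\rightarrow V^*$ has finite kernel.
\end{defi}

We produce Heisenberg triples recursively, starting from $(G,1,\Ql)$. A \emph{rule} does one of two things with each triple $(H,N,\cL)$ it meets. It may declare the triple terminal, which is allowed only if the triple is Heisenberg. Otherwise it chooses a connected normal subgroup $N'$ of $H$ such that $N\subsetneq N'\subseteq Q$, $N'/N$ is commutative, and $\cL$ extends to $N'$; the recursion then continues with all the triples $(\mathrm{Stab}_H(\cL'),N',\cL')$, where $\cL'$ extends $\cL$. We require these choices to be compatible with $F$ and with conjugation by $G$.

\vspace{2mm} The recursion stops because $\dim N$ increases. Let $\mathfrak{T}$ be the set of terminal triples. By restricting $\cL$, one recovers from a terminal triple the whole chain leading to it. In particular, its stabiliser in $G$ is $H$.

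\begin{lemm}[cf.\ {\cite[\S7]{Bo}}]\label{lemm: reduction}
There is a canonical rule, independent of $F$. For any rule, induction gives a bijection
\begin{equation*}
\coprod_{(H,N,\cL)\in\mathfrak{T}^F/G^F}\Irr(H^F\mid\chi)\longrightarrow\Irr(G^F),
\end{equation*}
where $\Irr(-\mid\chi)$ denotes the irreducible representations lying over $\chi$.
\end{lemm}

\begin{proof}
Let $Z/N$ be the identity component of the centre of $V$, and put $N':=(Z\cap\ker\varphi_Z)^{\circ}$. By (M3) this is a permitted choice, unless $N'=N$. In that case the kernel of $\varphi_Z$ on the nilpotent group $V$ is a normal subgroup meeting the centre in a finite group, so it is finite. Then $\dim V\leq\dim Z/N$, thus $Z=Q$ and the triple is Heisenberg.

\vspace{2mm} The extensions of $\cL$ to $N'$ form a torsor under the connected group $(N'/N)^*$. By Lang's theorem and (M2), the $F$-stable ones correspond bijectively to the extensions of $\chi$ to $N'^F$, and these exhaust $\Irr(N'^F\mid\chi)$. Now apply the Clifford correspondence at each step.
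\end{proof}

Let $(H,N,\cL)$ be Heisenberg. Take a maximal torus $S$ of $H$, and put
\begin{equation*}
T:=Z_{H^{\circ}}(S)=S\times Q^S.
\end{equation*}
Choose a generic cocharacter $\lambda$ of $S$, that is, one whose centraliser in $H^{\circ}$ is $T$. Let $H_{+}$ and $H_-$ be the connected unipotent subgroups contracted to $1$ by $\lambda$ and $\lambda^{-1}$, respectively (see \cite[\S2.1]{CGP}); similar notation applies to $N$, $Q$, $V$, and $\Gamma$.

\vspace{2mm} The local system $\cL$ is trivial on $N_{+}$, and likewise on $N_-$. Indeed, its pull-backs along the contraction and the projection $\mathbb{A}^1\times N_+\rightarrow N_+$ agree over $\mathbb{G}_m$, hence everywhere by normality. Therefore $\cL\boxtimes\Ql$ descends from $N\rtimes H_+$ to a multiplicative local system $\cL_U$ on
\begin{equation*}
U:=NH_+.
\end{equation*}
It is the unique extension of $\cL$ trivial on $H_+$, so it is $T$-equivariant.

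\begin{defi}\label{defi: datum}
Fix a rule. A \emph{Deligne--Lusztig datum} $\dd$ consists of a triple $(H,N,\cL)\in\mathfrak{T}^F$, an $F$-stable maximal torus $S$ of $H$, and a representation $\theta\in\Irr(T^F)$ lying over $\chi|_{(N^S)^F}$. With $G^F$ and $T^F$ acting by left and right translation, we put
\begin{equation*}
R(\dd):=H^*_c(L^{-1}(U),L^*\cL_U)\otimes_{\Ql[T^F]}\theta.
\end{equation*}
\end{defi}

Note that $U$ need not be $F$-stable. Note also that $\theta$ is an elementary object, because $T^F/(N^S)^F$ is abelian. We put $W(\dd):=\mathrm{Stab}_{G^F}(\dd)/T^F$, which is a subgroup of the finite group $N_H(S)/T$.

\begin{thm}\label{main theorem}
The virtual representation $R(\dd)$ is independent of $\lambda$, and:
\begin{itemize}
\item[(i)] The inner product formula \eqref{main result} holds. In particular, $\pm R(\dd)$ is irreducible if and only if $W(\dd)=1$.

\item[(ii)] One has $\dim R(\dd)=(-1)^{\dim U/(U\cap FU)}\cdot q^{-\dim U/(U\cap T)}\cdot[G^F:T^F]\cdot\dim\theta$.

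\item[(iii)] The regular representation of $G^F$ is
\begin{equation*}
\sum_{\dd}\frac{\dim R(\dd)}{|W(\dd)|}R(\dd),
\end{equation*}
where $\dd$ runs over the data up to $G^F$-conjugation. In particular, every irreducible representation of $G^F$ occurs in some $R(\dd)$.
\end{itemize}
\end{thm}

For a reductive $G$ the only triple is $(G,1,\Ql)$, and the theorem is \cite[6.8, 7.1, 7.5]{DL}; we will use this case in the proof.

\begin{exam}\label{exam: regular}
Let $G$ come from $\mathbb{G}$ over $\mathcal{O}_r$, with $r\geq2$. We use the notation of \cite{Ch17}, in which upper indices denote congruence kernels. Put $b:=\lceil r/2\rceil$, take $N'=G^{b}$ as the first step, and continue with the canonical rule.

\vspace{2mm} A regular character $\theta$ of $T^F$ gives a local system on $G^b$, corresponding to a linear form on the Lie algebra which is a unit on every coroot. So its connected stabiliser is $TG^{r-b}$, and the recursion ends with $H^{\circ}=TG^{r-b}$ and $N=T^1G^b$. For a suitable $\lambda$ our group $U$ is $T^1\ltimes FU^{r-b,b}$, with $\cL_U$ pulled back from $T^1$. As
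\begin{equation*}
L^{-1}(U)=L^{-1}(FU^{r-b,b})\times^{(T^1)^F}T^1,
\end{equation*}
$R(\dd)$ is the representation at page $b$ of \cite{Ch17}. By (i), \cite[Theorem 2.4]{Ch17}, and \cite{Lu04,St09}, all three inner products between it and Lusztig's representation are $\#\mathrm{Stab}_{W(T)^F}(\theta)$. So $R(\dd)$ is Lusztig's representation.
\end{exam}

\section{The Weil sheaf}\label{section: Weil}

Fix a Heisenberg triple, together with $S$ and $\lambda$. We have $V=V_-\times V^S\times V_+$. Since $[Q_{\pm},Q_{\pm}Q^S]\subseteq N_{\pm}$, the group $V_{\pm}$ is orthogonal to $V_{\pm}\times V^S$ under $\varphi$. The finite group $\ker\varphi$ lies in $V^S$. So $\varphi$ induces injections, and hence bijections,
\begin{equation}\label{duality}
V_-\longrightarrow V_+^*,\qquad V_+\longrightarrow V_-^*.
\end{equation}
Let $Q'\subseteq Q$ be the pre-image of $V':=V_-\times V_+$, and let $U':=U\cap Q$ be that of $V_+$.

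\vspace{2mm} We first work with finite groups. Let $m$ be so divisible that all our objects are defined over $\mathbb{F}_{q^m}$, $S$ is split, and $q^m>3$. A subscript $m$ denotes the $\mathbb{F}_{q^m}$-points. We identify functions on $H_m$ with elements of the group algebra. Let $e$ and $e_+$ be the idempotents proportional to the trace functions of $\cL$ and $\cL_{U'}:=\cL_U|_{U'}$. The algebra $\cA:=e\Ql[H_m]$ is graded by $\Gamma_m$, with $\cA_1=e\Ql[Q_m]$.

\vspace{2mm} For $t\in S_m$, let $\epsilon(t)$ be the sign of the permutation of $V_{-,m}$ given by $t$. If $p=2$, then $\epsilon=1$, as $|S_m|$ is odd. If $p$ is odd, then Zolotarev's lemma, applied to an $S$-stable filtration of $V_-$ with one-dimensional quotients, shows that $\epsilon(t)$ is the quadratic character of $\det(t\mid\mathrm{Lie}\,V_-)$. So $\epsilon$ is the trace function of a rank one local system on $S$ independent of $m$. We extend $\epsilon$ trivially to $(SH_+)_m$.

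\begin{lemm}\label{lemm: w}
There are elements $w_{\gamma}\in\cA_{\gamma}$, for $\gamma\in\Gamma^{\circ}_m$, which commute with $\cA_1$ and satisfy $w_1=e$ and $w_{\gamma}w_{\delta}=w_{\gamma\delta}$. They are independent of $(S,\lambda)$, and compatible with every automorphism of $H^{\circ}_m$ preserving $Q_m$ and $e$. For $b\in(SH_+)_m$ one has
\begin{equation}\label{w on Borel}
w_{\pr(b)}=\epsilon(b)\sum_{v\in Q_m/(Q^SU')_m}v\,be_+\,v^{-1}.
\end{equation}
\end{lemm}

\begin{proof}
For a subgroup of $\Gamma_m$, giving elements $w_{\gamma}$ as in the first sentence is the same as extending every simple $\cA_1$-module $\eta$ to the pre-image of that subgroup. The correspondence lets $h$ act by $\eta(hw_{\pr(h)}^{-1})$.

\vspace{2mm} By \eqref{duality}, the $ve_+v^{-1}$ are orthogonal idempotents with sum $e$. The element $b$ commutes with $e_+$, and $be_+$ commutes with $(Q^SU')_m$, because $[b,Q^S]\subseteq Q_+$. So \eqref{w on Borel} defines such elements on the Borel subgroup $(S\Gamma_+)_m$. In the corresponding extension of $\eta=\bigoplus_{v\in V_{-,m}}ve_+\eta$, an element $t\in S_m$ acts as $\epsilon(t)$ times the permutation of the summands. So it has determinant $1$.

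\vspace{2mm} The same applies to $\lambda^{-1}$, hence $\eta$ is $\Gamma^{\circ}_m$-stable. It extends over a Sylow $p$-subgroup by the above, and over the other Sylow subgroups by coprimality, so it extends to $H^{\circ}_m$ (see \cite[8.16, 11.31]{Is}). As $\dim\eta$ is a power of $p$, we can choose the extension so that its determinant has $p$-power order. Since $q^m>3$, every linear character of $(S\Gamma_+)_m$ is trivial on $\Gamma_{+,m}$. Therefore this extension is unique, and it restricts to the one given by \eqref{w on Borel}. The uniqueness gives the remaining assertions.
\end{proof}

In particular, $\omega:=\sum_{\gamma}w_{\gamma}$ is central in $\cA$, and
\begin{equation}\label{omega}
h\omega=a_h\omega\quad\text{for}\ h\in H^{\circ}_m,\quad\text{where}\ a_h:=hw_{\pr(h)}^{-1}\in\cA_1^{\times}.
\end{equation}

\vspace{2mm} We now realise the $w_{\gamma}$ by a sheaf. For a variety $X$ and a morphism $a\colon X\rightarrow\Gamma$, let $\mathcal{D}(a)$ be the full subcategory of $D^b_c(X\times_{\Gamma}H)$ of complexes which are $(N,\cL)$-equivariant under translation. We call its objects families over $X$. Convolution relative to $X$ is the functor
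\begin{equation*}
\mathcal{D}(a)\times\mathcal{D}(b)\longrightarrow\mathcal{D}(ab),\qquad \cE*\cE':=\mathrm{mult}_!(\cE\boxtimes_X\cE')[\dim N](\dim N).
\end{equation*}
It is associative and commutes with base change, and its unit is $\one:=\cL[\dim N]$. A complex on a single coset of $Q$ is viewed as a constant family when necessary. Let $[\cE]$ be the trace function of $\cE$ divided by $(-q^m)^{\dim N}$; then $[\one]=e$, and $[\cE*\cE']=[\cE][\cE']$ on each fibre.

\vspace{2mm} We will often use the following consequence of \cite[1.1.2]{La}.
\begin{itemize}
\item[(C)] If two perverse sheaves have the same trace functions for all sufficiently divisible $m$, and one is geometrically simple, then they are isomorphic. In particular, a geometrically simple perverse sheaf is equivariant under a connected group if these trace functions are invariant.
\end{itemize}

\begin{prop}\label{prop: Weil}
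There is a family $\cW$ over $\Gamma^{\circ}$ such that $[\cW_{\gamma}]=w_{\gamma}$ for all sufficiently divisible $m$, and such that:
\begin{itemize}
\item[(a)] $\cW_1\cong\one$, and $a^*\cW*b^*\cW\cong(ab)^*\cW$ for all $a,b\colon X\rightarrow\Gamma^{\circ}$.

\item[(b)] Convolution with $a^*\cW$, on either side, is a $t$-exact equivalence.

\item[(c)] $\cL_{U'}*\cW|_{\Gamma_+}\cong\cL_U$, for every choice of $(S,\lambda)$.

\item[(d)] The isomorphism class of $\cW$ is fixed by $H$, and by $F$ if the triple is $F$-stable.
\end{itemize}
\end{prop}

\begin{proof}
We start over the torus. Let $S^0\subseteq S$ be the open set on which no non-zero weight of $\mathrm{Lie}\,H$ takes the value $1$. Choose a section $s$ of $Q_-\rightarrow V_-$, as a morphism of varieties. Since $t-1$ is an automorphism of $V_-$ for $t\in S^0$, the map
\begin{equation*}
S^0\times U'\times V_-\longrightarrow S^0Q',\qquad (t,u,v)\longmapsto s(v)\,tu\,s(v)^{-1}
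\end{equation*}
is an isomorphism. Transporting $\epsilon\boxtimes\cL_{U'}\boxtimes\Ql[\dim Q'](\dim V_+)$ along it gives a family $\cE$ over $S^0$. By \eqref{w on Borel} we have $[\cE_t]=w_t$, so each $\cE_t$ is equivariant under conjugation by $Q'$, by (C).

\vspace{2mm} We claim that $\cE_t*\cE_{t^{-1}}\cong\one$. This complex lives on $Q'$ and is conjugation equivariant. Pulling it back along $z\mapsto zuz^{-1}=[z,u]u$, we see that its stalk at $u$ vanishes unless $\varphi(u)$ is trivial on $V'$, that is, unless $u\in N$. The stalk at $1$ is the cohomology, shifted by $2\dim Q'+\dim N$, of a rank one local system on $tQ'$. This local system descends to $tV'$, on which conjugation by $V'$ is simply transitive, so it is constant. The claim follows. Thus the family $\cE_t*\cE_{t^{-1}}$ is the product of $\one$ with a sheaf on $S^0$ having one-dimensional stalks and trace function $1$. After shrinking $S^0$, keeping it stable under inversion, this sheaf is constant.

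\vspace{2mm} It follows that, after any base change to a variety $X$, convolution with $\cE$ is an equivalence whose inverse has the same form. It is left $t$-exact. Indeed, $\cE$ is a local system on a variety smooth over $X$, shifted by the relative dimension. So for a perverse $P$ the complex $\cE\boxtimes_XP$ is perverse. It descends to a perverse sheaf on the product contracted over $N$, and $\cE*P$ is the $!$-direct image of the latter under an affine morphism. Such a direct image is left $t$-exact by Artin's theorem \cite[4.1.2]{BBD}. As the inverse is left $t$-exact too, the equivalence is $t$-exact. The same holds on the other side, and for the conjugates of $\cE$ by morphisms $X\rightarrow H$.

\vspace{2mm} Next we pass to the big cell. Fix $t_0\in S^0$. The map $(x,t,y)\mapsto{^xt}\cdot{^yt_0}$ identifies $\Gamma_-\times S^0\times\Gamma_+$ with a dense open subset $\Omega\subseteq\Gamma^{\circ}$. Lifting $x$ and $y$ by sections of $H_{\pm}\rightarrow\Gamma_{\pm}$, we obtain a family $\cW^0:={^x\cE_t}*{^y\cE_{t_0}}$ over $\Omega$. For $\delta\in\Omega$ we obtain a family $\cW^0*\cW^0_{\delta}$ over $\Omega\delta$, and finitely many of these open sets cover $\Gamma^{\circ}$.

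\vspace{2mm} By Lemma~\ref{lemm: w}, each of these families has the functions $w_{\gamma}$. After a shift by $\dim\Gamma$, each is a geometrically simple perverse sheaf, being the image of the constant family $\one$ under a $t$-exact equivalence. By (C) they agree over the intersection of the open sets. So they are the restrictions of a single intermediate extension, which we denote by $\cW[\dim\Gamma]$.

\vspace{2mm} Convolution with $a^*\cW$ is $t$-exact, because this can be checked locally on $X$. In (a) it suffices to treat the two projections from $X=\Gamma^{\circ}\times\Gamma^{\circ}$. Now each of (a), (c), and (d) compares, up to a common shift, a perverse sheaf with a geometrically simple one. They have the same trace functions by Lemma~\ref{lemm: w}; for (c) use that $e_+w_{\pr(x)}=xe_+$ for $x\in H_{+,m}$. So (C) applies. Finally, (a) provides the inverse in (b).
\end{proof}

\section{Proof of Theorem~\ref{main theorem}}\label{section: proof}

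Fix a datum $\dd$. The variety $L^{-1}(U)$ is the disjoint union of the translates of $L^{-1}(U)\cap H^{\circ}$ by $G^F/H^{\circ F}$, so $R(\dd)$ is induced from $H^{\circ F}$. Until we return to $G^F$, the Lang map is that of $H^{\circ}$.

\vspace{2mm} For a representation $\rho$ of $H^{\circ F}$ put $\cF_{\rho}:=\Hom_{H^{\circ F}}(\rho,L_*\Ql)$, and use the same notation for other connected groups. These are exactly the local systems equivariant under the twisted conjugation $x\mapsto h^{-1}xF(h)$. The construction is compatible with tensor products, with inflation from $\Gamma^{\circ F}$, and with restriction to connected $F$-stable subgroups. We have $\cF_{\chi}=\cL^{-1}$ on $N$, and
\begin{equation}\label{multiplicity}
\Hom_{H^{\circ F}}\big(\rho,H^i_c(L^{-1}(U),L^*\cL_U)\big)=H^i_c(U,\cF_{\rho}\otimes\cL_U).
\end{equation}

\vspace{2mm} In this section, $\one$, $\cW$, and $\cA$ refer to the triple $(H,N,\cL^{-1})$. The complex $\one*\cF_{\rho}$ is equivariant under twisted conjugation, and its stalk at $1$ is $\Hom_{N^F}(\rho,\chi)$. So for an irreducible $\rho$ it is $\cF_{\rho}$ if $\rho$ lies over $\chi$, and zero otherwise. In the latter case \eqref{multiplicity} vanishes.

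\vspace{2mm} By \eqref{duality} and (M2), the commutator pairing on $V'^F$ is non-degenerate. Thus $\Irr(Q'^F\mid\chi)$ has a single element $\eta'$, of dimension $q^{\dim V_+}$. As $Q'^F$ and $(Q^S)^F$ commute modulo $\ker\chi$, the members of $\Irr(Q^F\mid\chi)$ are the representations
\begin{equation*}
\eta=\eta'\otimes\eta_0,\qquad \eta_0\in\Irr((Q^S)^F\mid\chi).
\end{equation*}
Consider
\begin{equation*}
X':=\{x\in Q'\mid L(x)\in U'\},\qquad E:=\bigoplus_iH^i_c(X',L^*\cL_{U'}),
\end{equation*}
on which $Q'^F$ acts by left translation and $T^F$ acts by conjugation. Put $d:=\dim V_+/(V_+\cap FV_+)$. The theorem will follow from two lemmas.

\begin{lemm}\label{lemm a}
The space $E$ is concentrated in one degree, of the same parity as $d$. The group $Q'^F$ acts on it by $\eta'$, and $(Q^S)^F$ acts trivially. Neither the parity of $d$ nor the $Q'^F\rtimes T^F$-module $E$ depends on $\lambda$.
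\end{lemm}

\begin{lemm}\label{lemm b}
Every $\eta\in\Irr(Q^F\mid\chi)$ has an extension $\tilde{\eta}$ to $H^{\circ F}$ such that, for all $(S,\lambda)$, the complex
\begin{equation*}
\mathcal{K}_{\eta}:=\pr_!(\cF_{\tilde{\eta}}|_U\otimes\cL_U)
\end{equation*}
on $\Gamma_+$ is constant. The map $\eta\mapsto\tilde{\eta}$ is $H^F$-equivariant.
\end{lemm}

Let us first deduce the theorem. By Gallagher's theorem \cite[6.17]{Is}, the members of $\Irr(H^{\circ F}\mid\chi)$ are the $\tilde{\eta}\otimes\sigma$ with $\sigma\in\Irr(\Gamma^{\circ F})$, and these are distinct. For such a $\rho$, \eqref{multiplicity} is $H^i_c(\Gamma_+,\mathcal{K}_{\eta}\otimes\cF_{\sigma})$.

\vspace{2mm} The stalk of $\mathcal{K}_{\eta}$ at the $T^F$-fixed point $1$ is $\Hom_{Q'^F}(\tilde{\eta},E)$. By Lemma~\ref{lemm a}, the pull-back of $\tilde{\eta}$ to $Q'^F\rtimes T^F$ is $E\otimes(\xi\boxtimes\eta_0)$, for a character $\xi$ of $S^F$ depending only on $\eta$ and $S$. So this stalk is the dual of $\xi\boxtimes\eta_0$. Since $\mathcal{K}_{\eta}$ is constant, it can be taken out of the cohomology, $T^F$-equivariantly. What remains is $H^*_c(\Gamma_+,\cF_{\sigma})$, the multiplicity space of $\sigma$ in the cohomology of a classical Deligne--Lusztig variety. Writing $\theta=\theta_s\boxtimes\eta_0$, we get
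\begin{equation}\label{algebraisation}
R(\dd)=(-1)^d\Ind_{H^{\circ F}}^{G^F}\big(\tilde{\eta}\otimes R_{S}^{\Gamma^{\circ}}(\bar{\theta})\big),\qquad\text{where}\ \bar{\theta}:=\theta_s\xi^{-1}.
\end{equation}
This is independent of $\lambda$. Moreover, $(S,\theta)\mapsto(S,\eta,\bar{\theta})$ is an $H^F$-equivariant bijection.

\vspace{2mm} By Lemma~\ref{lemm: reduction}, both sides of \eqref{main result} vanish unless the two triples are $G^F$-conjugate. So we can assume that they are equal, and compute the inner product in $H^F$. By Mackey's formula and \cite[6.8]{DL}, it is $|S^F|^{-1}|Q^F|^{-1}$ times the number of $h\in H^F$ carrying the tuple $(\pr(S),\eta,\bar{\theta})$ of $\dd'$ to that of $\dd$. Two $F$-stable maximal tori of $H$ with the same image in $\Gamma$ are $Q^F$-conjugate, and $N_Q(S)=Q^S$. So each coset $Q^Fh$ of such elements contains exactly $|(Q^S)^F|$ elements carrying $\dd'$ to $\dd$. This proves (i).

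\vspace{2mm} For (ii), insert in \eqref{algebraisation} the formulae $\dim\eta=q^{\dim V_+}\dim\theta$ and
\begin{equation*}
\dim R_S^{\Gamma^{\circ}}(\bar{\theta})=(-1)^{\dim\Gamma_+/(\Gamma_+\cap F\Gamma_+)}q^{-\dim\Gamma_+}[\Gamma^{\circ F}:S^F],
\end{equation*}
and use $\dim Q/Q^S=2\dim V_++\dim N/N^S$.

\vspace{2mm} For (iii), Lemma~\ref{lemm: reduction} shows that the regular representation is the sum of the $[G^F:H^F]\Ind_{N^F}^{G^F}\chi$ over $\mathfrak{T}^F/G^F$. We have
\begin{equation*}
\Ind_{N^F}^{H^{\circ F}}\chi=\sum_{\eta}(\dim\eta)\,\tilde{\eta}\otimes\Ql[\Gamma^{\circ F}].
\end{equation*}
By \cite[7.5]{DL} and \eqref{algebraisation}, the regular representation thus lies in the span of the $R(\dd)$. Its coefficients are then determined by (i).

\vspace{2mm} It remains to prove the two lemmas.

\begin{proof}[Proof of Lemma~\ref{lemm a}]
The group $U'':=U'\cap F^{-1}U'=N(Q_+\cap F^{-1}Q_+)$ is connected, of codimension $d$ in $U'$, and $\cL_{U'}$ agrees with $F^*\cL_{U'}$ on it. Let $\overline{E}$ be the analogue of $E$ for $\cL^{-1}$. As after \eqref{multiplicity}, $E$ is a multiple of $\eta'$, and $\overline{E}$ is a multiple of its dual. By the K\"unneth formula and \cite[Lemma 3.1]{Ch17}, $(E\otimes\overline{E})^{Q'^F}$ is the cohomology of
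\begin{equation*}
Q'^F\backslash(X'\times X')\cong\Sigma:=\{(x,x',y)\in U'\times U'\times Q'\mid xF(y)=yx'\},
\end{equation*}
with coefficients $\cL_{U'}$ in $x$ and $\cL_{U'}^{-1}$ in $x'$.

\vspace{2mm} As $U'$ is normal in $Q'$ and $x'=y^{-1}xy\cdot L(y)$, we have $\Sigma\cong U'\times X'$. On $U'\times\{y\}$ the coefficient system is multiplicative, and by \eqref{duality} it is non-trivial unless $y\in U'$. So only $y\in U'\cap X'=U''$ contributes, and on $U'\times U''$ the coefficient system is constant. Therefore $(E\otimes\overline{E})^{Q'^F}$ is one-dimensional, in degree $2(d+2\dim U'')$. In particular $E\cong\eta'$.

\vspace{2mm} Meanwhile, $L^*\cL_{U'}$ descends to $X'/U''$, a smooth affine variety of dimension $d$. So $E$ and $\overline{E}$ live in degrees at least $d+2\dim U''$, and hence in exactly that degree.

\vspace{2mm} An element $c\in(Q^S)^F$ centralises $Q'^F$ modulo $\ker\chi$. So it acts on
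\begin{equation*}
E=\eta'\otimes\bigoplus_iH^i_c(U',\cF_{\eta'}\otimes\cL_{U'})
\end{equation*}
through the second factor. The local system here descends to the connected variety $V_+$. As $c$ acts trivially on $V_+$ and on the stalk at the identity, it acts trivially on $E$.

\vspace{2mm} We turn to the dependence on $\lambda$. For generic cocharacters $\lambda$ and $\mu$, let $d(\lambda,\mu)$ be the dimension of the part of $V'$ which is positive for $\lambda$ and negative for $\mu$. Three generic cocharacters split $V'$ into eight pieces according to signs. Two pieces are orthogonal if they share a sign, so opposite pieces have equal dimensions. It follows that $d(\lambda,\mu)=d(\mu,\lambda)$, and that
\begin{equation*}
d(\lambda,\mu)+d(\mu,\nu)+d(\nu,\lambda)=\dim V'-\dim V_{+++}-\dim V_{---}
\end{equation*}
is even. Since $d(F\lambda,F\mu)=d(\lambda,\mu)$, the parity of $d=d(\lambda,F\lambda)$ is independent of $\lambda$.

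\vspace{2mm} Finally, let $t\in S^F$. Apply the fixed point formula \cite[3.2]{DL} to the covering of $X'$, of $p$-power degree, which defines $L^*\cL_{U'}$. It shows that $(-1)^d\mathrm{Tr}(t\mid E)$ is the Euler characteristic of $L^*\cL_{U'}$ on $(X')^t$. This is the variety $X'$ formed with the connected groups $(Q')^t$ and $N^t$. These groups again satisfy \eqref{duality}, because $V'=(V')^t\times(t-1)V'$ is an orthogonal decomposition. By what we have proved, the Euler characteristic is non-zero and independent of $\lambda$. Two extensions of $\eta'$ to $Q'^F\rtimes S^F$ differ by a character of $S^F$, so these traces determine $E$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemm b}]
By Proposition~\ref{prop: Weil}(b), $\cW*\cF_{\eta}[\dim H]$ is a geometrically simple perverse sheaf on $H^{\circ}$. Its trace function is a multiple of $\omega f$, where $f:=[\cF_{\eta}]\in\cA_1$. The equivariance of $\cF_{\eta}$ gives $af=fF(a)$ for all $a\in\cA_1$, and Lemma~\ref{lemm: w} gives $a_{F(h)}=F(a_h)$. So by \eqref{omega}
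\begin{equation*}
h^{-1}\,\omega f\,F(h)=\omega\,a_h^{-1}fF(a_h)=\omega f\qquad\text{for all}\ h\in H^{\circ}_m.
\end{equation*}
By (C), the sheaf is equivariant under twisted conjugation. This action is transitive, so $\cW*\cF_{\eta}\cong\cF_{\tilde{\eta}}$ for a representation $\tilde{\eta}$ of $H^{\circ F}$. Restricting to $Q$ shows that $\tilde{\eta}$ extends $\eta$, and the $H^F$-equivariance follows from Proposition~\ref{prop: Weil}(d).

\vspace{2mm} By Proposition~\ref{prop: Weil}(c) we have an isomorphism of families over $\Gamma_+$
\begin{equation*}
\cL_{U'}^{-1}*\cF_{\tilde{\eta}}\cong\cL_U^{-1}*\cF_{\eta}.
\end{equation*}
Restrict both sides to $U$, and use that $\cL_U$ is multiplicative. Up to a common shift, the left hand side becomes $\cL_U^{-1}\otimes\pr^*\mathcal{K}_{\eta}$, and the right hand side becomes $\cL_U^{-1}\otimes R\Gamma_c(U',\cF_{\eta}\otimes\cL_{U'})$. So $\pr^*\mathcal{K}_{\eta}$ is constant. As $U\rightarrow\Gamma_+$ has a section, $\mathcal{K}_{\eta}$ is constant.
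\end{proof}

Theorem~\ref{main theorem} is now proved.

\section{Character sheaves}\label{section: character sheaves}

On each component $D$ of a possibly disconnected reductive group $\Gamma$, Lusztig has defined a set of simple $\Gamma^{\circ}$-equivariant perverse sheaves, the admissible complexes. We use the following theorem \cite[Theorem 21.21]{LuIV}: If $D$ is $F$-stable, then the characteristic functions of the $F$-stable admissible complexes form a basis of the $\Gamma^{\circ F}$-invariant functions on $D^F$. The Weil sheaf allows us to transport these complexes to a Heisenberg triple $\tau=(H,N,\cL)$.

\vspace{2mm} For $\gamma\in\Gamma$, let $\cM_{\gamma}$ be the set of simple perverse sheaves on $\pr^{-1}(\gamma)$ which are $(N,\cL)$-equivariant under translation and $Q$-equivariant under conjugation. We call a function $f$ a $\chi$-function if $f(nh)=\chi(n)f(h)$ for all $n\in N^F$.

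\begin{lemm}\label{lemm: coset}
If $\tau$ and $\gamma$ are $F$-stable, then the characteristic functions of the $F$-stable members of $\cM_{\gamma}$ form a basis of the $Q^F$-invariant $\chi$-functions on $\pr^{-1}(\gamma)^F$.
\end{lemm}

\begin{proof}
The connected unipotent group $\widetilde{N}\rtimes Q$ acts on $\pr^{-1}(\gamma)$ by translation and conjugation. Its orbits are closed, of codimension $\dim V^{\gamma}$. Put $Z/N:=(V^{\gamma})^{\circ}$. As in the proof of Proposition~\ref{prop: Weil}, a member of $\cM_{\gamma}$ is supported on those $h$ for which $\varphi_Z(h)$ is trivial. Since $\varphi_Z\colon V\rightarrow(Z/N)^*$ is surjective, this locus has codimension $\dim V^{\gamma}$, so it is a finite union of orbits.

\vspace{2mm} Thus $\cM_{\gamma}$ consists of the shifted irreducible equivariant local systems on orbits, on which $\ker(\widetilde{N}\rightarrow N)$ acts as it does on $\cL$. By Lang's theorem, the $F$-stable irreducible equivariant local systems on an orbit of a connected group give a basis of the invariant functions on its rational points. The condition on the kernel singles out the $\chi$-functions.
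\end{proof}

Let $D$ be the component of $\gamma$. For $M\in\cM_{\gamma}$ we have a family $\cW*M$ over $D$; let $\cM_D$ be the set of these families. Each $\cW_{\delta}$ is $Q$-equivariant by (C). So by Proposition~\ref{prop: Weil}(a) and (b), $\cM_D$ is independent of $\gamma$, and restriction to any fibre is a bijection $\cM_D\rightarrow\cM_{\gamma}$. Put
\begin{equation*}
\mathcal{P}(\tau):=\{\cE\otimes\pr^*A\mid D\in\Gamma/\Gamma^{\circ},\ \cE\in\cM_D,\ A\ \text{admissible on}\ D\}.
\end{equation*}

\begin{lemm}\label{lemm: basis}
The members of $\mathcal{P}(\tau)$ are simple $H^{\circ}$-equivariant perverse sheaves, permuted by $H$. If $\tau$ is $F$-stable, then the characteristic functions of the $F$-stable members form a basis of the $H^{\circ F}$-invariant $\chi$-functions on $H^F$.
\end{lemm}

\begin{proof}
The complex $(\cW*M)\otimes\pr^*A$ is the image of $A\boxtimes M$ under a $t$-exact equivalence. So it is simple perverse, and it determines $A$ and $M$. The trace function of $\cW*M$ is a multiple of $\omega[M]$. It is $H^{\circ}_m$-invariant by \eqref{omega}, because $[M]$ commutes with $\cA_1$. So the equivariance follows from (C), and the stability under $H$ follows from Proposition~\ref{prop: Weil}(d).

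\vspace{2mm} Write $t_{\cE}$ for the characteristic function of an $F$-stable $\cE\in\cM_D$. By Lemma~\ref{lemm: coset}, every $Q^F$-invariant $\chi$-function on $\pr^{-1}(D)^F$ is uniquely of the form $\sum_{\cE}t_{\cE}\cdot(f_{\cE}\circ\pr)$. It is $H^{\circ F}$-invariant if and only if every $f_{\cE}$ is $\Gamma^{\circ F}$-invariant. Now apply Lusztig's theorem.
\end{proof}

For $P\in\mathcal{P}(\tau)$, let $H_P\subseteq H$ be the stabiliser of its isomorphism class, and put $\Pi:=H_P/H^{\circ}$. The pairs $(h,{^hP}\cong P)$, taken modulo $H^{\circ}$, form a central extension $\widetilde{\Pi}$ of $\Pi$ by $\Ql^{\times}$. If $\rho$ is an irreducible representation of $\widetilde{\Pi}$ on which each scalar acts by its inverse, then $P\otimes\rho$ is $H_P$-equivariant.

\begin{defi}
For $\tau\in\mathfrak{T}$ and $(P,\rho)$ as above, let $\mathcal{C}(\tau,P,\rho)$ be the $!$-direct image of the complex defined by $P\otimes\rho$ under
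\begin{equation*}
G\times^{H_P}H\longrightarrow G,\qquad (g,h)\longmapsto ghg^{-1}.
\end{equation*}
We call these conjugation equivariant complexes the \emph{character sheaves} of $G$.
\end{defi}

With the canonical rule this definition does not involve $F$. As already for solvable groups (see \cite{De17}), the character sheaves need not be simple perverse sheaves.

\begin{thm}\label{thm: character sheaves}
The equivariant complex $\mathcal{C}(\tau,P,\rho)$ determines $(\tau,P,\rho)$ up to $G$-conjugation. The characteristic functions of the $F$-stable character sheaves, for the Frobenius structures induced from $P\otimes\rho$, form a basis of the class functions on $G^F$. Those attached to $\tau$ span the same space as the irreducible characters attached by Lemma~\ref{lemm: reduction} to the $F$-stable conjugates of $\tau$.
\end{thm}

\begin{proof}
The chains leading to two distinct terminal triples branch at two distinct local systems on the same group $N'$. So the convolution of their objects $\one$ vanishes, by (M1). Hence convolution with the object $\one$ of a triple not conjugate to $\tau$ kills $\mathcal{C}(\tau,P,\rho)$. Convolution with that of $\tau$ retains only the part over $H/H_P\subseteq G/H_P$, which is the $H$-equivariant sheaf induced from $P\otimes\rho$. This gives the first assertion.

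\vspace{2mm} For an $F$-stable pair $(\tau,P)$, let $f_P$ be the sum of the $G^F$-conjugates of the characteristic function of $P$, extended by zero. By Lemma~\ref{lemm: reduction} and Lemma~\ref{lemm: basis}, the non-zero $f_P$, one for each $G^F$-orbit of pairs, form a basis of the class functions, compatible with the decomposition according to triples.

\vspace{2mm} Fix an $F$-stable $G$-orbit of pairs. By Lang's theorem it has an $F$-stable member $(\tau,P)$, and the $G^F$-orbits of its $F$-stable members $(\tau_a,P_a)$ are indexed by the $F$-conjugacy classes $a$ of $\Pi$. A lift $\tilde{a}\in\widetilde{\Pi}$ specifies a Frobenius structure on $P_a$. The stabiliser of $(\tau_a,P_a)$ in $G^F$ multiplies the characteristic function of $P_a$ by the commutator of $\tilde{a}F$ with the $F$-centraliser of $a$. So $f_{P_a}\neq0$ if and only if this commutator is trivial; call such a class $a$ regular.

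\vspace{2mm} For an $F$-stable $\rho$, the Lefschetz trace formula on $G/H_P$ shows that the characteristic function of $\mathcal{C}(\tau,P,\rho)$ is
\begin{equation*}
\sum_a\frac{\mathrm{Tr}(\tilde{a}F\mid\rho)}{|\mathrm{Stab}_{G^F}(\tau_a,P_a)|}f_{P_a}.
\end{equation*}
The twisted group algebra of $\Pi$ is semisimple, so the $F$-twisted characters of its $F$-stable simple modules form a basis of its $F$-twisted traces. The regular classes index another basis. Hence the matrix $(\mathrm{Tr}(\tilde{a}F\mid\rho))$, with $a$ regular, is square and invertible, and the theorem follows.
\end{proof}

\section{General linear groups}\label{section: GL}

Let $G(k)=\mathrm{GL}_n(\mathcal{O}^{\mathrm{ur}}_r)$ and $G^F=\mathrm{GL}_n(\mathcal{O}_r)$, where $\mathcal{O}^{\mathrm{ur}}$ is the maximal unramified extension of $\mathcal{O}$. Here the recursion can be kept inside unit groups of subalgebras, in the spirit of the theorem of Gutkin and Halasi \cite{Ha}.

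\begin{thm}\label{thm: GL}
There is a rule for which the following holds. Every irreducible character of $\mathrm{GL}_n(\mathcal{O}_r)$ is a $\mathbb{Q}$-linear combination of the $R(\dd)$, and the characteristic functions of the $F$-stable character sheaves are, up to scalars, exactly the irreducible characters.
\end{thm}

\begin{proof}
We keep all triples in the form $(B^{\times},1+I,\cL)$, where $B$ is an $\mathcal{O}^{\mathrm{ur}}$-subalgebra of the matrix algebra, and $I$ is an ideal contained in its radical $J$. By (M2), statements about $\varphi_Z$ and about stabilisers can be tested on trace functions over large finite fields. We work over such a field, write $\chi$ for the trace function of $\cL$, and put
\begin{equation*}
\langle x,y\rangle:=\chi(1+xy)\chi(1+yx)^{-1}
\end{equation*}
whenever $xy,yx\in I$. Multiplying out gives
\begin{equation}\label{additivity}
\langle x_1+(1+x_1y)x_2,y\rangle=\langle x_1,y\rangle\langle x_2,y\rangle.
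\end{equation}
If $y\in I$, then $\langle x,y\rangle=1$ for every unit $x$, as $\chi$ is invariant. Every element of $B$ is a sum of two units, so \eqref{additivity} gives $\langle B,I\rangle=1$.

\vspace{2mm} Let $I_1:=\{y\in J\mid yJ+Jy\subseteq I\}$ and $Z:=1+I_1$. By the above, the pairing on $J\times I_1$ depends only on the classes modulo $I$, and it satisfies $\langle xb,y\rangle=\langle x,by\rangle$ and $\langle bx,y\rangle=\langle x,yb\rangle$ for $b\in B$. It is the commutator pairing. Indeed, $y':=y(1+x)^{-1}$ and $x':=(1+y')^{-1}x$ are congruent to $y$ and $x$ modulo $I$, and
\begin{equation*}
1+y=(1+y')(1+y'x'),\qquad {^{1+x}(1+y)}=(1+y')(1+x'y').
\end{equation*}
So $Q\cap\ker\varphi_Z=1+I_2$ for an ideal $I_2$. Put $I':=I_1\cap I_2$. If $I'=I$, then $I_2=I$, because $J$ is nilpotent. In this case $Z=Q$ by dimension, and the triple is Heisenberg with $\varphi$ injective; we declare it terminal.

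\vspace{2mm} Otherwise we take $N':=1+I'$. Given an extension $\cL'$, define the pairing using its trace function. The set of $x\in B$ with $\langle x,I'\rangle=1$ contains $I'$, so it is closed under addition by \eqref{additivity}. It is also closed under scalars, and the units in it are those fixing $\cL'$. Thus the stabiliser of $\cL'$ is the unit group of its own linear span, which is a subalgebra, and the recursion continues in the required form.

\vspace{2mm} For an $F$-stable terminal triple, $H=B^{\times}$ is connected, $\Gamma^F$ is a product of general linear groups over finite fields, and $\Irr(Q^F\mid\chi)$ has a single element $\eta$. So the irreducible characters attached to the triple are the $\Ind_{H^F}^{G^F}(\tilde{\eta}\otimes\sigma)$. Each $\sigma$ is a $\mathbb{Q}$-linear combination of Deligne--Lusztig characters (see \cite{LS}), so the first assertion follows from \eqref{algebraisation}.

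\vspace{2mm} As $\varphi$ is injective, we have $\cM_{\Gamma}=\{\cW\}$. By Proposition~\ref{prop: Weil}(a), the characteristic function of $\cW$ for $F$, normalised at $1$, gives elements $w_{\gamma}$ as in the first sentence of Lemma~\ref{lemm: w}. By the correspondence at the start of the proof of that lemma, it is a multiple of the character of an extension of $\eta$. The characteristic functions of the $F$-stable admissible complexes on $\Gamma$ are the $\sigma$, up to scalars (a theorem of Lusztig; see \cite{Sh}). This gives the second assertion.
\end{proof}

\begin{thebibliography}{LNY26}

\bibitem[BBD82]{BBD} A.~Beilinson, J.~Bernstein, and P.~Deligne. Faisceaux pervers. \emph{Ast\'erisque} 100, 1982.

\bibitem[BC24]{BC} R.~Bezrukavnikov and C.~Chan. Generic character sheaves on parahoric subgroups. Preprint, 2024.

\bibitem[Boy10]{Bo} M.~Boyarchenko. Characters of unipotent groups over finite fields. \emph{Selecta Math.} 16, 2010.

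\bibitem[BD14]{BD} M.~Boyarchenko and V.~Drinfeld. Character sheaves on unipotent groups in positive characteristic: foundations. \emph{Selecta Math.} 20, 2014.

\bibitem[Cha24]{Chan} C.~Chan. The scalar product formula for parahoric Deligne--Lusztig induction. arXiv:2405.00671.

\bibitem[Che17]{Ch17} Z.~Chen. On the inner products of some Deligne--Lusztig type representations. arXiv preprint, 2017.

\bibitem[Che20]{Ch20} Z.~Chen. Flags and orbits of connected reductive groups over local rings. \emph{Math. Ann.} 376, 2020.

\bibitem[CS17]{CS17} Z.~Chen and A.~Stasinski. The algebraisation of higher Deligne--Lusztig representations. \emph{Selecta Math.} 23, 2017.

\bibitem[CS23]{CS23} Z.~Chen and A.~Stasinski. The algebraisation of higher level Deligne--Lusztig representations II: odd levels. arXiv:2311.05354.

\bibitem[CGP15]{CGP} B.~Conrad, O.~Gabber, and G.~Prasad. \emph{Pseudo-reductive groups}, second edition. Cambridge University Press, 2015.

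\bibitem[DL76]{DL} P.~Deligne and G.~Lusztig. Representations of reductive groups over finite fields. \emph{Ann. of Math.} 103, 1976.

\bibitem[Des16]{De16} T.~Deshpande. Minimal idempotents on solvable groups. \emph{Selecta Math.} 22, 2016.

\bibitem[Des17]{De17} T.~Deshpande. Character sheaves on neutrally solvable groups. \emph{Represent. Theory} 21, 2017.

\bibitem[GL12]{GL} A.~Genestier and S.~Lysenko. Geometric Weil representation in characteristic two. \emph{J. Inst. Math. Jussieu} 11, 2012.

\bibitem[GH07]{GH} S.~Gurevich and R.~Hadani. The geometric Weil representation. \emph{Selecta Math.} 13, 2007.

\bibitem[Hal04]{Ha} Z.~Halasi. On the characters and commutators of finite algebra groups. \emph{J. Algebra} 275, 2004.

\bibitem[HW13]{HW} G.~Henniart and C.-H.~Wang. Weil representations over finite fields and Shintani lift. \emph{J. Algebra} 388, 2013.

\bibitem[Isa76]{Is} I.~M.~Isaacs. \emph{Character theory of finite groups}. Academic Press, 1976.

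\bibitem[Lau87]{La} G.~Laumon. Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil. \emph{Publ. Math. IH\'ES} 65, 1987.

\bibitem[LNY26]{LNY} B.~Liu, S.~Nie, and Z.~Yu. A geometric construction of supercuspidal representations. arXiv:2610.34326.

\bibitem[Lus79]{Lu79} G.~Lusztig. Some remarks on the supercuspidal representations of $p$-adic semisimple groups. \emph{Proc. Sympos. Pure Math.} 33, Part 1, 1979.

\bibitem[Lus04a]{Lu04} G.~Lusztig. Representations of reductive groups over finite rings. \emph{Represent. Theory} 8, 2004.

\bibitem[Lus04b]{LuIV} G.~Lusztig. Character sheaves on disconnected groups, IV. \emph{Represent. Theory} 8, 2004.

\bibitem[Lus06]{Lu06} G.~Lusztig. Character sheaves and generalizations. In \emph{The unity of mathematics}, Progr. Math. 244, 2006.

\bibitem[LS77]{LS} G.~Lusztig and B.~Srinivasan. The characters of the finite unitary groups. \emph{J. Algebra} 49, 1977.

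\bibitem[Nie24]{Nie} S.~Nie. Decomposition of higher Deligne--Lusztig representations. arXiv:2406.06430.

\bibitem[Sho95]{Sh} T.~Shoji. Character sheaves and almost characters of reductive groups, I and II. \emph{Adv. Math.} 111, 1995.

\bibitem[Sta09]{St09} A.~Stasinski. Unramified representations of reductive groups over finite rings. \emph{Represent. Theory} 13, 2009.

\bibitem[Sta11]{St11} A.~Stasinski. Extended Deligne--Lusztig varieties for general and special linear groups. \emph{Adv. Math.} 226, 2011.

\bibitem[Tak26]{Ta} Y.~Takaya. Characteristic-free approaches around Yu's construction. arXiv:2605.03638.

\bibitem[Yu26]{Yu} Z.~Yu. Characteristic functions of parahoric character sheaves. arXiv:2609.19860.

\end{thebibliography}

\end{document}
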